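\documentclass{amsart}
\usepackage{amssymb,amscd}
\def\Ascr{\mathcal A}\def\Cscr{\mathcal C}\def\Escr{\mathcal E}
\def\Fscr{\mathcal F}\def\Gscr{\mathcal G}\def\Lscr{\mathcal L}
\def\Oscr{\mathcal O}\def\Pscr{\mathcal P}\def\Rscr{\mathcal R}
\def\Sscr{\mathcal S}\def\Tscr{\mathcal T}
\def\PP{\mathbb P}\def\ZZ{\mathbb Z}
\DeclareMathOperator{\coh}{coh}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\qgr}{qgr}\DeclareMathOperator{\Id}{id}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
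\numberwithin{equation}{section}

\title{The contraction theorem for non-commutative spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a noetherian non-commutative space of arbitrary dimension and
let $Z$ be a proper closed subspace with ample conormal bimodule. We show
that $Z$ can be contracted to a point, and that the resulting space is
again noetherian. More generally we contract a closed subspace along a
proper morphism. These are non-commutative versions of the contraction
theorems of Grauert, Artin and Fujiki. We give criteria for the
contraction to be smooth or projective, and we answer a question of Van
den Bergh on abstract blowing down.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a variety, let $i:Z\to X$ be a closed subvariety and let
$p:Z\to S$ be a proper map. By theorems of Grauert \cite{Gr}, Artin
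\cite{Ar} and Fujiki \cite{Fu}, the fibres of $p$ can be collapsed inside
$X$ if the conormal sheaf of $Z$ is sufficiently positive along them. One
obtains a square of analytic or algebraic spaces
\begin{equation}\label{square}
\begin{CD}
Z @>i>> X\\
@VpVV @VV\pi V\\
S @>>j> X'
\end{CD}
\end{equation}
A non-commutative space is known only through its category of coherent
sheaves. So there the problem is to construct $\coh(X')$ directly, and to
prove that it is noetherian.

Van den Bergh \cite{VdB1} gave such a construction for a $(-1)$-curve on
a surface, and he asked whether its abstract version preserves the
noetherian property. Since then Castelnuovo's theorem has been proved for
elliptic algebras by Rogalski, Sierra and Stafford \cite{RSS}, and for
birationally ruled non-commutative surfaces by Rains \cite{Ra}. See also
\cite{CN} for maps from a surface onto a curve. Kuznetsov, Liu and Perry
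\cite{KLP} generalize the construction of \cite{VdB1} to an abstract
setting modelled on maps with one-dimensional fibres. They observe that
their tilts need not be noetherian, which is an obstacle to iterating
them as larger fibres would require.

In this paper we prove a contraction theorem with no restriction on the
dimension or the singularities of $X$, $Z$ and $S$. We do not tilt.
Write $D(X)$ for the \emph{bounded above} derived category, let all
functors be derived, and put
\begin{align*}
\Sscr&=\{(A,G,\phi)\mid A\in D(X),\ G\in D(S),\
 \phi:p^*G\xrightarrow{\sim} i^*A\},\\
\Sscr^{\le0}&=\{(A,G,\phi)\in\Sscr\mid A\in D^{\le0}(X),\
 G\in D^{\le0}(S)\}.
\end{align*}
This makes sense for the non-commutative spaces of \S\ref{spaces}, which
include all noetherian abelian categories. In that generality the ideal
and the conormal bimodule of $Z$ are the functors
\[
I=\fib(\Id\to i_*i^*),\qquad J=\fib(i^*i_*\to\Id)[-1].
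\]
For a commutative Cartier divisor they act on sheaves by tensoring with
$\Oscr_X(-Z)$ and $\Oscr_Z(-Z)$. Ampleness is defined by Serre vanishing
and global generation. Our main result is the following.

\begin{theorem}\label{main}
Let $i:Z\to X$ be a closed immersion and let $p:Z\to S$ be a proper
morphism of noetherian non-commutative spaces. Assume that
\begin{itemize}
\item[(A)] $J$ is $p$-ample;
\item[(B)] $p_*J^mp^*$ is right $t$-exact for all $m\ge1$.
\end{itemize}
Then $\Sscr^{\le0}$ is the aisle of a $t$-structure on $\Sscr$ with
noetherian heart, and $\Sscr=D(X')$ for a space $X'$. There is a square
\eqref{square} in which $\pi$ is proper, $j$ is a closed immersion, and
$\pi$ induces an equivalence
\[
\coh(X'\setminus S)\cong\coh(X\setminus Z).
\]
Moreover $I$ is $\pi$-ample, and the ideal of $S$ in $X'$ is
$\pi_*I\pi^*$.
\end{theorem}

Condition (B) says that the powers of the conormal bimodule have no
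higher direct images. If $S$ is a point we can remove it, and we obtain
Grauert's criterion in any codimension.

\begin{theorem}\label{grauert}
Let $X$ be a noetherian non-commutative space over a field $k$, with a
distinguished object $\Oscr_X\in\coh(X)$. Let $Z$ be a closed subspace
such that $(Z,i^*\Oscr_X)$ is proper over $k$ and $J$ is ample. Then
there is a square \eqref{square} of noetherian spaces with $S=\Spec k$,
in which $\pi$ is proper, $j$ is a closed immersion, and $\pi$ induces an
equivalence $\coh(X'\setminus S)\cong\coh(X\setminus Z)$.
\end{theorem}

All positivity is imposed on $Z$. We do not assume that $X$ is
projective, or that $I$ has the Artin--Rees property, or that its Rees
algebra or its completion is noetherian.

If $Z\to S$ is a projective bundle and $J$ is the twist by $\Oscr(1)$,
then $X'$ is smooth when $X$ is, and Orlov's blowup formula holds
(Theorem \ref{smooth}). Under the usual condition on a polarization,
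$X'$ is projective (Theorem \ref{proj}). In \S\ref{single} we return to
Van den Bergh's question. The answer is positive under a numerical
condition of Castelnuovo type, and negative in general, already on
$\PP^2$. In \S\ref{comm} we compare with the commutative contraction.

The definition of $\Sscr$ is suggested by Milnor and Ferrand patching
\cite{Fe}, and by descent for abstract blowup squares \cite{HLP}. In
those results $X'$ is a commutative space which is available beforehand.
When $p^*$ is fully faithful, our $t$-structure is the one called
connectively induced in \cite{KLP}.

\section{Spaces}\label{spaces}
In order to form fibre products we use stable $\infty$-categories and
exact functors \cite[Ch.~1]{Lu}. We write $\Map$ for mapping spectra. Our
$t$-structures are indexed cohomologically, and $A\le n$ means
$A\in D^{\le n}$. If $\mathcal X$ and $\mathcal Y$ are classes of
objects, then $\mathcal X*\mathcal Y$ consists of the middle terms of the
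triangles $A\to E\to B$ with $A\in\mathcal X$, $B\in\mathcal Y$. This
operation is associative \cite[\S1.3]{BBD}.

A (noetherian, non-commutative) \emph{space} $X$ is a stable
$\infty$-category $D(X)$ with a left complete $t$-structure, such that
every object is bounded above and the heart $\coh(X)$ is noetherian. The
bounded objects form $D^b(X)$. A noetherian abelian category defines a
space, namely the left completion of its bounded derived category. For a
noetherian scheme or algebraic space we take $D^-_{\coh}$.

Let us spell out left completeness. Write $A_m\to-\infty$ if for each
$n$ we have $A_m\le -n$ for $m\gg0$. Call a tower
$\cdots\to A_1\to A_0$ \emph{convergent} if its cones tend to $-\infty$.
Left completeness means that $\bigcap_nD^{\le n}=0$, and that every
convergent tower has a limit $A$ with $\cone(A\to A_m)\to-\infty$. Call a
functor \emph{bounded} if it sends $D^{\le0}$ into $D^{\le c}$ for some
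$c$. Bounded functors preserve limits of convergent towers.

A \emph{proper morphism} $p:Z\to S$ is a right $t$-exact functor
$p^*:D(S)\to D(Z)$ with a bounded right adjoint $p_*$. For instance, if
$Z$ is $k$-linear, an object $\Oscr_Z\le0$ defines a proper morphism to
$\Spec k$ when the spaces $\Hom(\Oscr_Z,F[a])$, $F\in\coh(Z)$, are finite
dimensional and vanish for $a$ larger than a fixed number.

A right $t$-exact endofunctor $T$ of $D(Z)$ is \emph{$p$-ample} if for
each $B\le0$ and all $m\gg0$
\begin{equation}\label{ample}
p_*T^mB\le0,\qquad \cone(p^*p_*T^mB\to T^mB)\le-1 .
\end{equation}
Since $p_*$ is bounded, it is enough to check this for $B\in\coh(Z)$.

\begin{lemma}\label{closed}
Let $(i^*,i_*)$ be an adjoint pair between categories with
$t$-structures, with $i_*$ $t$-exact, and put $I=\fib(\Id\to i_*i^*)$.
The following are equivalent.
\begin{enumerate}
\item On hearts, $i_*$ is fully faithful with image closed under
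subquotients.
\item $I$ is right $t$-exact, and $i_*$ kills no non-zero object of the
heart.
\end{enumerate}
\end{lemma}
\begin{proof}
The functor $I$ is right $t$-exact if and only if the unit
$F\to i_*H^0i^*F$ is onto for all $F$ in the heart. Under (1) the image
of the unit lies in the image of $i_*$, so it is everything by the
universal property. Assume (2). For $F=i_*B$ the unit is split injective,
hence invertible. So the counit $H^0i^*i_*B\to B$ is invertible, which
gives full faithfulness. An inclusion $F\subset i_*B$ factors through the
unit of $F$, which is therefore invertible. The statement on quotients
follows by exactness.
\end{proof}

A proper morphism $i:Z\to X$ as in the lemma is a \emph{closed
immersion}. For example, a homogeneous ideal $\mathfrak a$ in a
noetherian connected graded algebra $R$ gives a closed immersion
$\Proj R/\mathfrak a\to\Proj R$ of the spaces of \cite{AZ}, with
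$I=-\otimes^L_R\mathfrak a$. The finite extensions of objects of
$i_*\coh(Z)$ form a Serre subcategory of $\coh(X)$. The quotient is by
definition $\coh(X\setminus Z)$.

If $gf$ is the identity then $\fib(f)\cong\fib(g)[-1]$. So with $J$ as in
the introduction, the triangle identities give
\begin{equation}\label{IJ}
i^*I\cong Ji^*,\qquad Ii_*\cong i_*J .
\end{equation}
In particular $J$ is right $t$-exact. We call $Z$ a \emph{divisor} if $I$
and $J$ are $t$-exact autoequivalences.

\section{The formalism of lax fibre products}
This section contains two lemmas, each of which will be used twice.

Let $T_1:D(X_1)\to D(Z)$ and $T_2:D(X_2)\to D(Z)$ be right $t$-exact
functors between spaces. Let $\Pscr$ be the stable $\infty$-category of
triples $(A,G,\phi)$, where $\phi:T_2G\to T_1A$ is an arbitrary map. We
usually suppress $\phi$. Fibres and cones are computed componentwise, and
\begin{equation}\label{maps}
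\Map((A,G),(A',G'))=\Map(A,A')\times_{\Map(T_2G,T_1A')}\Map(G,G').
\end{equation}
We write $(A,G)\le n$ if $A\le n$ and $G\le n$. Convergent towers in
$\Pscr$ have limits, which are also computed componentwise.

\begin{lemma}\label{iterate}
Let $\delta:\Pscr\to D(Z)$ be a bounded functor with a bounded right
adjoint $K$. Put $\Theta=\fib(\delta K\to\Id)[-1]$, and assume that
$\Theta^mB\to-\infty$ for all $B$. Then the inclusion of $\ker\delta$ in
$\Pscr$ has a right adjoint $\rho$, and $\rho K=0$. The object $\rho P$
is the limit of the convergent tower
\[
P_0=P,\qquad P_{m+1}=\fib(P_m\to K\delta P_m),
\]
and $\delta P_m\cong\Theta^m\delta P$.
\end{lemma}
\begin{proof}
The composition $\delta\to\delta K\delta\to\delta$ is the identity, so
$\delta P_{m+1}\cong\Theta\delta P_m$. Hence the tower converges, and
$\delta\rho P=\lim\delta P_m=0$. If $\delta C=0$ then $\Map(C,KB)=0$ for
all $B$. Thus $\Map(C,\rho P)=\Map(C,P)$ and $\rho K=0$.
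\end{proof}

The second lemma is a variant of an argument in \cite[\S1.3]{BBD}.

\begin{lemma}\label{sort}
Let $\Sscr$ be a stable $\infty$-category and let $j^*:\Sscr\to D(S)$
have a right adjoint $j_*$. Assume that $\fib(j^*j_*G\to G)\le-1$
whenever $G\le0$. Let $\Tscr$, $\Tscr^{\le0}$, $\Tscr^{\ge1}$ be the
closures under finite extensions of $j_*D(S)$, $j_*D^{\le0}(S)$,
$j_*D^{\ge1}(S)$. Then $(\Tscr^{\le0},\Tscr^{\ge1})$ defines a
$t$-structure on $\Tscr$, and $j_*$ kills no non-zero object of
$\coh(S)$.
\end{lemma}
\begin{proof}
By adjunction, $\Hom(G,G')\to\Hom(j_*G,j_*G')$ is bijective if $G\le0$
and $G'\ge0$. This gives the orthogonality and the last claim. Put
$\mathcal U=j_*D^{\le0}(S)$ and $\mathcal V=j_*D^{\ge1}(S)$. An object of
$\mathcal V*\mathcal U$ is the fibre of a map $j_*G\to j_*G'$ with $G$,
$G'$ as above. Hence
$\mathcal V*\mathcal U\subset j_*D(S)\subset\mathcal U*\mathcal V$. It
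follows that
$(j_*D(S))^{*n}\subset\mathcal U^{*n}*\mathcal V^{*n}$ for all $n$.
\end{proof}

\section{Abstract contraction}
In this section we prove Theorem \ref{main}. Fix $c\ge0$ with
$p_*D^{\le0}\subset D^{\le c}$. Let $\Pscr$ be the category of triples
$(A,G,\phi:p^*G\to i^*A)$, and put $\delta(A,G,\phi)=\cone\phi$. Thus
$\Sscr=\ker\delta$. For $B\in D(Z)$ define
\[
KB=(i_*B,\ p_*JB[1],\ p^*p_*JB[1]\to JB[1]\to i^*i_*B).
\]
Since $JB[1]$ is the fibre of $i^*i_*B\to B$, formula \eqref{maps} gives
\[
\Map((A,G),KB)=\fib\bigl(\Map(i^*A,B)\to\Map(p^*G,B)\bigr)
=\Map(\delta(A,G),B).
\]
So $K$ is right adjoint to $\delta$, and the counit is induced by
$i^*i_*B\to B$. The functor $\Theta$ of Lemma \ref{iterate} is therefore
given by a triangle
\begin{equation}\label{theta}
p^*p_*JB\to JB\to\Theta B .
\end{equation}
When $p^*$ is fully faithful and $J$ is a twist, this is a rotation
functor as in \cite{Ku}.

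Call $B\in D(Z)$ \emph{positive} if $B\le0$ and $p_*J^mB\le0$ for all
$m\ge1$. Every $B\le-c$ is positive, and by (B) so is $p^*G$ for
$G\le0$. Positive objects are stable under extensions, $[1]$ and $J$. By
\eqref{theta} they are also stable under $\Theta$.

The next lemma is the main point. It takes the place of the finite
generation of the ring of formal functions along $Z$.

\begin{lemma}\label{key}
We have $\Theta^mB\to-\infty$ for every $B\in D(Z)$.
\end{lemma}
\begin{proof}
Let $\Gscr_n$ be the class of those $B$ for which $\Theta^mB\le-n$ for
$m\gg0$. It is closed under extensions, $\Gscr_n[1]=\Gscr_{n+1}$, and
$B\in\Gscr_n$ if and only if $\Theta B\in\Gscr_n$. Every object is a
shift of a positive one, so it is enough to show that positive objects
lie in $\Gscr_n$ for all $n\ge0$. They lie in $\Gscr_0$, since $\Theta$
preserves them. In particular $D^{\le-c-n}(Z)\subset\Gscr_n$.

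Assume that all positive objects lie in $\Gscr_n$, and let $B$ be
positive. Then $p^*p_*JB$ is positive, so $p^*p_*JB[1]\in\Gscr_{n+1}$.
By \eqref{theta} we obtain
\begin{equation}\label{implies}
JB\in\Gscr_{n+1}\ \Longrightarrow\ \Theta B\in\Gscr_{n+1}\
\Longrightarrow\ B\in\Gscr_{n+1}.
\end{equation}
On the other hand, by (A), for each $B'\le a$ there is an $m$ with
$\Theta J^mB'\le a-1$. Hence some word in $J$ and $\Theta$ sends $B$ into
$D^{\le-c-n-1}(Z)\subset\Gscr_{n+1}$. All the intermediate objects are
positive. Applying \eqref{implies} to each of them in turn, we find
$B\in\Gscr_{n+1}$.
\end{proof}

Lemma \ref{iterate} now yields a right adjoint $\rho:\Pscr\to\Sscr$. For
$C=(A,G)\in\Sscr$ put $\pi^*C=A$ and $j^*C=G$. By \eqref{maps} these
functors have right adjoints $\pi_*$ and $j_*$, and
\[
\pi_*A=\rho(A,p_*i^*A),\qquad j_*G=\rho(0,G),\qquad \pi_*IA=\rho(A,0).
\]
In the first formula $\phi$ is the counit. From $i^*\pi^*=p^*j^*$ we get
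$\pi_*i_*=j_*p_*$. The maps $(A,0)\to(A,G)\to(A,p_*i^*A)$ give, for any
$(A,G)\in\Pscr$, triangles
\begin{gather}
\pi_*IA\to\rho(A,G)\to j_*G,\label{tr1}\\
j_*\fib(G\to p_*i^*A)\to\rho(A,G)\to\pi_*A.\label{tr2}
\end{gather}
Let $\Escr\subset\coh(X)$ be the Serre subcategory generated by
$i_*\coh(Z)$.

\begin{lemma}\label{estimates}
Let $P=(A,G)\in\Pscr$.
\begin{enumerate}
\item The cone of $\pi^*\rho P\to A$ has its cohomology in $\Escr$.
\item If $P\le0$ and $\delta P$ is positive, then $\rho P\le0$.
\item If $G\le0$, then $j_*G\le0$ and $\fib(j^*j_*G\to G)\le-1$.
\item If $A\le0$, then for $m\gg0$ we have $\pi_*I^mA\le0$, and the cone
of $\pi^*\pi_*I^mA\to I^mA$ is $\le-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(A_m,G_m)$ be the tower with limit $\rho P$, and put
$B_m=\Theta^m\delta P$. There are triangles
\begin{equation}\label{steps}
A_{m+1}\to A_m\to i_*B_m,\qquad p_*JB_m\to G_{m+1}\to G_m .
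\end{equation}
The first one proves (1). The map $A_m\to i_*B_m$ is the composition of
the unit with $i_*$ of $i^*A_m\to B_m$. So there is also a triangle
$IA_m\to A_{m+1}\to i_*p^*G_m$. In (2) all $B_m$ are positive, and by
induction $(A_m,G_m)\le0$ for all $m$. This proves (2).

For (3) take $P=(0,G)$. Then $B_m=\Theta^m(p^*G)[1]$. Hence $B_m$ is
positive and $p_*JB_m\le-1$, and we conclude by (2) and \eqref{steps}.

For (4) take $P=(I^mA,p_*i^*I^mA)$ with $m\gg0$. By \eqref{IJ} and (A),
$i^*I^mA$ is positive, $P\le0$ and $B_0\le-1$. So $B_0$ is positive and
(2) applies. By \eqref{theta} and induction $B_a\le-1$ for all $a$. Now
use the first triangle in \eqref{steps}.
\end{proof}

By (3), Lemma \ref{sort} applies, and we use its notation. If $A\le0$
then the cone of $\pi_*I^{a+1}A\to\pi_*I^aA$ is $j_*p_*J^ai^*A$, which is
$\le c$. Together with (4) this shows
\begin{equation}\label{push}
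\pi_*A\le c\quad\text{and}\quad\pi_*A\in\Sscr^{\le0}*\Tscr
\qquad\text{for all }A\le0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The $t$-structure.} Let $\Sscr^{\ge1}$ be the right orthogonal of
$\Sscr^{\le0}$. By adjunction it contains $\pi_*D^{\ge1}(X)$ and
$\Tscr^{\ge1}$. We also know that $\Tscr^{\le0}\subset\Sscr^{\le0}$. Take
$C=(A,G)\in\Sscr$, and apply $\rho$ to the triangle
$(\tau_{\le0}A,0)\to(A,G)\to(\tau_{\ge1}A,G)$. We obtain
\[
\pi_*I\tau_{\le0}A\to C\to\rho(\tau_{\ge1}A,G).
\]
By \eqref{push}, \eqref{tr2} and Lemma \ref{sort} it follows that
\begin{equation}\label{decomp}
\fib(C\to\pi_*\tau_{\ge1}\pi^*C)\in\Sscr^{\le0}*\Tscr
=\Sscr^{\le0}*\Tscr^{\ge1}.
\end{equation}
Thus $C\in\Sscr^{\le0}*\Sscr^{\ge1}$, and we have a $t$-structure. Every
object is bounded above, and left completeness is checked on the two
components. Let $\Cscr$ be the heart.

\emph{The closed immersion.} The functor $j_*$ is $t$-exact. By
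\eqref{tr1} the fibre of $C\to j_*j^*C$ is $\pi_*I\pi^*C=\rho(A,0)$. If
$C\le0$ then $\delta(A,0)\cong p^*G$ is positive, so this fibre is
$\le0$. Hence Lemma \ref{closed} applies to $j$. Consequently the finite
extensions of objects of $j_*\coh(S)$ form a Serre subcategory $\Lscr$ of
$\Cscr$, and they are noetherian. Objects of $\Tscr$ have their
cohomology in $\Lscr$.

\emph{The complement.} Consider the adjoint functors $u=H^0\pi^*$ and
$v=H^0\pi_*$ between $\Cscr$ and $\coh(X)$. If $C\in\Sscr^{\ge1}$, then
the fibre in \eqref{decomp} lies in $\Sscr^{\ge1}$, and therefore in
$\Tscr^{\ge1}$. After a shift we obtain for each $C\in\Cscr$ a triangle
\begin{equation}\label{heart}
T\to C\to\pi_*uC,\qquad T\in\Tscr^{\ge0}.
\end{equation}
By Lemma \ref{estimates}(1), the objects of $\pi^*\Tscr$ and the cones of
the maps $\pi^*\pi_*A\to A$ have their cohomology in $\Escr$. Hence
\eqref{heart} shows that $H^a\pi^*C\in\Escr$ for $a\neq0$. It also shows
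that $C\to vuC$ has kernel and cokernel in $\Lscr$. For $F\in\coh(X)$ we
have $\tau_{\ge1}\pi_*F\in\Tscr$ by \eqref{push}. Hence
$H^a\pi_*F\in\Lscr$ for $a\ne0$, and $uvF\to F$ has kernel and cokernel
in $\Escr$. Finally $u\Lscr\subset\Escr$, and $v\Escr\subset\Lscr$
because $\pi_*i_*=j_*p_*$. So $u$ and $v$ induce inverse exact
equivalences between $\Cscr/\Lscr$ and $\coh(X)/\Escr$.

\emph{The noetherian property.} Let $C_0\to C_1\to\cdots$ be epimorphisms
in $\Cscr$. Since $u$ is right exact and $\coh(X)$ is noetherian, there
is an $n$ such that $uC_n\to uC_m$ is invertible for all $m\ge n$. Then
the kernels of the maps $C_n\to C_m$ are contained in the kernel of
$C_n\to vuC_n$. The latter lies in $\Lscr$, so they stabilize.

Thus $\Sscr$ defines a space $X'$. The morphism $\pi$ is proper by
\eqref{push}, and $I$ is $\pi$-ample by Lemma \ref{estimates}(4).
\end{proof}

\begin{example}
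Let an elliptic curve $Z$ be a divisor in $X$, and assume that $J$ acts
on sheaves by $\tau^*(-\otimes M)$, where $\tau$ is an automorphism and
$M$ is a line bundle of positive degree. Then (A) and (B) hold with
$S=\Spec k$. This is the situation of the anticanonical curve on a
Sklyanin plane blown up in ten or more points \cite{VdB2}. No condition
on the position of the points is needed.
\end{example}

\begin{example}\label{pn}
Let $Z=\Proj R$ be a non-commutative projective space. By this we mean
that $R$ is noetherian, Artin--Schelter regular of dimension $\ge2$ and
generated in degree one. Assume that each cohomology object of
$J\Oscr(a)$ is a sum of objects $\Oscr(b)$ with $b>a$. The commutative
model is $\PP^n$ with normal bundle $\Oscr(-1)^r$, the centre of a
standard flip. Then (A) and (B) hold with $S=\Spec k$. Indeed, let
$\Rscr_a$ be the closure under extensions of $D^{\le-c-1}(Z)$ and the
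$\Oscr(b)[q]$ with $b\ge a$, $q\ge0$. Every $B\le0$ lies in some
$\Rscr_a$, and $J\Rscr_a\subset\Rscr_{a+1}$. The objects of $\Rscr_0$
satisfy \eqref{ample} with $m=0$.
\end{example}

\begin{remark}
If $p^*$ is an equivalence then so is $\pi^*$. For instance, for
$Z=\PP^n$ as in Example \ref{pn}, the same argument verifies (A) and (B)
when $S$ is given by the Beilinson algebra. We obtain a second noetherian
heart in $D(X)$, in which $Z$ is replaced by $n+1$ points. For $n=1$
compare \cite{Br,VdB3}.
\end{remark}

\begin{remark}
We do not claim that $D^b(X')$ is always the bounded derived category of
$\coh(X')$, even if this holds for $X$, $Z$ and $S$. It is so in the
situation of Theorem \ref{proj}.
\end{remark}

\section{Thickening}
To remove condition (B) we replace $I$ by a high power. In general the
corresponding subspace is a derived one, which our definition allows.

\begin{proposition}\label{thick}
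Every closed immersion $i:Z\to X$ is a composition of closed immersions
$e:Z\to Z_2$ and $i_2:Z_2\to X$, such that the ideal of $i_2$ is $I^2$
and every $Q\in D(Z_2)$ lies in a triangle
\begin{equation}\label{double}
e_*Je^*Q\to Q\to e_*e^*Q .
\end{equation}
\end{proposition}
\begin{proof}
Let $\eta$ and $\epsilon$ be the unit and counit of $(i^*,i_*)$. This
time let $\Pscr$ consist of the triples $(B,B',s:B'\to i^*i_*B)$ with
$B,B'\in D(Z)$, and put $\delta(B,B',s)=\cone(\epsilon s:B'\to B)$. By
\eqref{maps}, $\delta$ has the right adjoint $KE=(E,JE[1])$, where $s$ is
the canonical map. The counit $\delta KE\to E$ is a retraction of the map
$E\to\delta KE$, whose cone is $JE[2]$. So $\Theta E\cong JE[1]$, and
Lemma \ref{iterate} applies.

Put $D(Z_2)=\ker\delta$ and $e^*(B,B')=B'$. The right adjoint of $e^*$ is
$e_*E=\rho(0,E)$. The tower computing $e^*e_*E$ starts with $E$, and its
successive fibres are $J^mE[m]$, $m\ge1$. So Lemma \ref{sort} applies as
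well. In $\Pscr$ we have triangles
\[
(B,0)\to(B,B')\to(0,B'),\qquad (B,0)\to KB\to(0,JB[1]).
\]
Applying $\rho$ and using $\rho K=0$ gives \eqref{double}. Hence
$\Tscr=D(Z_2)$, and we have a $t$-structure in which $Q\le0$ if and only
if $e^*Q\le0$. It is left complete. By \eqref{double}, Lemma \ref{closed}
applies to $e$, and each object of the heart is an extension of two
objects of $e_*\coh(Z)$. So the heart is noetherian, $Z_2$ is a space and
$e$ is a closed immersion.

Define $i_2^*A=(i^*A,i^*A,i^*\eta_A)$. By \eqref{maps} this functor has
the right adjoint
\[
i_{2*}(B,B',s)=i_*B\times_{i_*i^*i_*B}i_*B',
\]
the two maps being $\eta_{i_*B}$ and $i_*s$. From $e^*i_2^*=i^*$ we get
$i_{2*}e_*=i_*$. Therefore $i_{2*}$ is $t$-exact and kills no non-zero
object of the heart. Write $U=i_*i^*$. The unit
$A\to UA\times_{U^2A}UA$ is given by the naturality square of $\eta$ for
the map $\eta_A:A\to UA$. Its fibre is thus
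$\fib(I\eta_A:IA\to IUA)=I^2A$. As $I^2$ is right $t$-exact, $i_2$ is a
closed immersion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grauert}]
Put $\Gamma=\RHom(\Oscr_X,-)$, so that $p_*=\Gamma i_*$. Since $J$ is
ample there is an $m_0\ge1$ such that $p_*J^mi^*\Oscr_X\le0$ for
$m\ge m_0$. If $m_0=1$ then (B) holds, and Theorem \ref{main} applies.

Otherwise we pass to $(Z_2,i_2^*\Oscr_X)$. Let $J_2$ be its conormal
functor, let $Q\in D^{\le0}(Z_2)$ and put $B=e^*Q$. By \eqref{IJ} we have
$i_{2*}J_2^mQ=I^{2m}i_{2*}Q$. So \eqref{double} gives triangles
\begin{equation}\label{twom}
i_*J^{2m+1}B\to i_{2*}J_2^mQ\to i_*J^{2m}B .
\end{equation}
Taking $m=0$ shows that $Z_2$ is proper over $k$.

Consider the objects $A\le0$ of $D(X)$ such that $\Gamma A\le0$ and
$H^0A$ is generated by the maps $\Oscr_X\to A$. They form a class closed
under extensions. An object $\le0$ on a closed subspace satisfies
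\eqref{ample} with $m=0$ if and only if its direct image lies in this
class. So $J_2$ is ample, by \eqref{twom}. Finally, \eqref{twom} for
$Q=i_2^*\Oscr_X$ shows that for $Z_2$ we may replace $m_0$ by
$\lceil m_0/2\rceil$.

After finitely many steps we reach $m_0=1$. This proves the theorem,
since $\coh(X\setminus Z_2)=\coh(X\setminus Z)$.
\end{proof}

\section{Smoothness and projectivity}
In this section we keep the hypotheses of Theorem \ref{main}, and we
assume that $Z$ is a divisor.

We say that $p$ is a \emph{projective bundle with $J=\Oscr(1)$} if $p^*$
is $t$-exact and fully faithful, and for some $\ell\ge1$ the following
hold.
\begin{enumerate}
\item $p_*J^{-a}p^*=0$ for $0<a<\ell$.
\item The categories $J^{-a}p^*D^b(S)$, $1\le a\le\ell$, generate
$D^b(Z)$ as a thick subcategory.
\end{enumerate}
An example is a non-commutative projective space with $J$ the degree
shift. The next result is the analogue of the blowing down criterion of
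Castelnuovo, Kodaira and Nakano \cite{Na}.

\begin{theorem}\label{smooth}
Let $p$ be a projective bundle with $J=\Oscr(1)$. Then $\pi^*$ is fully
faithful and sends $\coh(X')$ into $D^{[-\ell,0]}(X)$. There is a
semi-orthogonal decomposition
$D^b(X)=\langle\mathcal K,\pi^*D^b(X')\rangle$, where $\mathcal K$ is
generated by the $i_*B$ with $B\in D^b(Z)$ and $p_*B=0$. If $X$ has
homological dimension at most $d$, then $X'$ has homological dimension at
most $d+\ell$.
\end{theorem}
Here homological dimension is measured by the groups $\Hom(F,F'[a])$,
with $F$ and $F'$ in the heart.
\begin{proof}
Full faithfulness follows from \eqref{maps}. By \eqref{theta},
$\Theta J^{-a}p^*$ equals $J^{1-a}p^*$ for $1<a\le\ell$, and it is zero
for $a=1$. So $\Theta^\ell$ vanishes on $D^b(Z)$, and for bounded objects
the tower \eqref{steps} is constant after $\ell$ steps. Both $i^*$ and
$\Theta$ send $D^{\ge0}$ into $D^{\ge-1}$. So if $A\ge0$ and $G\ge0$,
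then $B_m\ge-m-2$ in the towers for $\pi_*A$ and $j_*G$. Hence
$\pi^*\pi_*A\ge-\ell$ and $\pi^*j_*G\ge-\ell$. By \eqref{heart} we get
$\pi^*C\ge-\ell$ for $C\in\coh(X')$. This also gives the bound on the
homological dimension.

In the tower for $\pi_*A$, each $B_m$ is the cone of a counit of
$(p^*,p_*)$, so $p_*B_m=0$. Hence for bounded $A$ the cone of
$\pi^*\pi_*A\to A$ lies in $\mathcal K$. Since $\pi_*\mathcal K=0$ we are
done.
\end{proof}

Now let all spaces and functors be $k$-linear. A sequence
$(E_n)_{n\in\ZZ}$ in $\coh(X)$ is \emph{ample} if every $F\in\coh(X)$ has
the following two properties. For $n\gg0$ we have $\RHom(E_n,F)\le0$. For
each $n_0$, $F$ is a quotient of a finite sum of objects $E_n$ with
$n\ge n_0$. We use the $\ZZ$-algebra form of the Artin--Zhang theorem
\cite[\S11.1]{SV}: a $\Hom$-finite noetherian category with an ample
sequence is equivalent to $\qgr$ of the $\ZZ$-algebra
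$\bigoplus_{m\le n}\Hom(E_n,E_m)$, and this $\ZZ$-algebra is noetherian.

In the next theorem one should think of $L_n$ as $\Oscr_X(-nH)$, where
$H$ is trivial on $Z$ and $H-Z$ is ample.

\begin{theorem}\label{proj}
Assume that $\coh(X)$ is $\Hom$-finite, that $S=\Spec k$, and that
$\Oscr_Z=p^*k$ lies in $\coh(Z)$ and has $\End(\Oscr_Z)=k$. Let
$L_n\in\coh(X)$ be objects such that $i^*L_n\cong\Oscr_Z$ and the
sequence $(I^{-n}L_n)$ is ample. Then the $\ZZ$-algebra
$R=\bigoplus_{m\le n}\Hom(L_n,L_m)$ is noetherian,
$\coh(X')\cong\qgr R$ and $D^b(X')\cong D^b(\qgr R)$.
\end{theorem}
In particular, if $L_n=\sigma^{-n}\Oscr_X$ for an autoequivalence
$\sigma$, then the graded ring
$\bigoplus_{n\ge0}\Hom(\Oscr_X,\sigma^n\Oscr_X)$ is right noetherian.
\begin{proof}
Put $L'_n=(L_n,k)\in\Sscr^{\le0}$. By \eqref{tr2} it lies in $\Cscr$, and
by \eqref{maps} we have $\Hom(L_n',L_m')=\Hom(L_n,L_m)$. The category
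$\Cscr$ is $\Hom$-finite by \eqref{heart} and adjunction. We will show
that $(L_n')$ is ample. Then every map $C\to C'[a]$ with $C,C'\in\Cscr$
and $a>0$ is killed by an epimorphism onto $C$, so that
$D^b(X')=D^b(\Cscr)$ by \cite[3.1.16]{BBD}.

Since $\RHom(L_n',j_*k)=k$, for $T\in\Lscr$ the complex $\RHom(L_n',T)$
is concentrated in degree zero, and its dimension is the length of $T$.

Let $C\in\Cscr$, $A=\pi^*C$ and $F=H^0A$. Fix $m\gg0$. Since $I$ is
$\pi$-ample and $t$-exact, $\pi_*I^mA\le0$ and its $H^0$ is
$C_1=\pi_*I^mF$. By \eqref{tr1} there is a map $\pi_*I^mA\to C$ with cone
in $\Tscr$. It induces $C_1\to C$, with kernel and cokernel in $\Lscr$.
For $n\ge m$, the complex $\RHom(L_n',C_1)=\RHom(L_n,I^mF)$ is an
extension of $\RHom(I^{-n}L_n,F)$ and the $p_*J^ai^*F$ with $m\le a<n$.
So it is $\le0$ for $n\gg0$, and then so is $\RHom(L_n',C)$.

It remains to prove generation. Dividing $C$ by the images of all maps
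$L'_n\to C$, $n\ge n_0$, and using the vanishing just proved, we may
assume that $\Hom(L_n',C)=0$ for $n\gg0$. We must show that $C=0$. For
$n\gg0$ every map $L_n'\to C_1$ factors through an object of $\Lscr$. So
every map $L_n\to I^mF$ vanishes in $\coh(X\setminus Z)$. There
$I\to\Id$ is invertible, so every map $I^{-n}L_n\to F$ vanishes there as
well. By ampleness $F\in\Escr$. Hence $C$ lies in $\Lscr$, and its length
is zero.
\end{proof}

\section{Blowing down a single object}\label{single}
The exceptional line of a non-commutative blowup \cite{VdB2} need not be
a closed subspace. So the setting of \cite{VdB1} calls for a separate
argument. We recall that setting.

Let $\Ascr$ be a noetherian $k$-linear abelian category. Let $N\in\Ascr$
satisfy $\RHom(N,N)=k$. Assume that the functors $\Ext^a(-,N)$ have
finite dimensional values and vanish for $a>2$, and that
$\Ext^2(-,N)^*$ is representable. Let $\Fscr$ consist of the objects all
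of whose non-zero subobjects have a non-zero map to $N$. Van den Bergh
shows that ${}^\perp N=\{A\in D^b(\Ascr)\mid\RHom(A,N)=0\}$ has a bounded
$t$-structure with heart
\[
\Cscr_N=\{A\in{}^\perp N\mid H^aA=0\text{ for }a\ne-1,0,\
H^{-1}A\in\Fscr\}.
\]
He asks whether $\Cscr_N$ is always noetherian, and if not, what further
conditions are needed \cite[\S4]{VdB1}.

\begin{proposition}
\begin{enumerate}
\item If $\dim\Ext^1(N',N)<\dim\Hom(N',N)$ for all non-zero
$N'\subset N$, then $\Cscr_N$ is noetherian.
\item If $\Ascr=\coh(\PP^2)$ and $N=\Oscr$, then $\Cscr_N$ is not
noetherian.
\end{enumerate}
\end{proposition}
Since $\Ext^2(N',N)=0$, the condition in (1) holds if the Euler form
$\chi(N/N',N)$ vanishes for all $N'\neq0$. This expresses that the proper
quotients of a $(-1)$-line are zero-dimensional.
\begin{proof}
(1) Let $C_0\to C_1\to\cdots$ be epimorphisms in $\Cscr_N$. They induce
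epimorphisms on $H^0$, which we may assume to be invertible. Then the
$F_m=H^{-1}C_m$ form a sequence in $\Fscr$ whose maps are inverted by
$\RHom(-,N)$. We show that any such sequence is eventually constant, by
induction on $h=\dim\Hom(F_m,N)$. If $h=0$ then $F_m=0$. Otherwise choose
compatible non-zero maps $F_m\to N$. Their images increase, so we may
assume that they are all equal to $N'$. The kernels $F_m'$ then form a
sequence of the same kind, and
\[
\dim\Hom(F'_m,N)\le h-\dim\Hom(N',N)+\dim\Ext^1(N',N)<h .
\]

(2) The hypotheses hold by Serre duality, and ${}^\perp N$ is generated
by $\Oscr(1)$ and $\Oscr(2)$. So no proper Serre subcategory of $\Cscr_N$
contains $E=\Oscr(1)\oplus\Oscr(2)$, and there is a maximal proper one.
If $\Cscr_N$ is noetherian then the quotient has a simple object, and by
maximality all its objects have finite length. Length in the quotient is
then an additive function on $K_0(\Cscr_N)=K_0({}^\perp N)$ which is
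non-negative on $\Cscr_N$ and positive on $E$.

Let $P$ be the cone of $(x,y):\Oscr(1)^2\to\Oscr(2)$. Since
$H^{-1}P=\Oscr$, it lies in $\Cscr_N$. The $5\times7$ matrix whose rows
are the shifts of $(x,y,z,0,0,0,0)$ defines a surjection
$\Oscr(1)^7\to\Oscr(2)^5$, and its kernel $M$ also lies in $\Cscr_N$. But
$[M]+4[P]+[E]=0$, a contradiction.
\end{proof}

The use of $K_0$ to rule out noetherian hearts is due to Yeqin Liu, in
the case of phantom categories. It is applied to induced $t$-structures
in \cite[\S1.2]{KLP}.

\section{The commutative case}\label{comm}
Finally we show that our construction agrees with the classical one.

\begin{proposition}
Let $f:X\to Y$ be a proper map of noetherian algebraic spaces. Let
$Z\subset X$ and $\iota:S\to Y$ be closed subspaces, such that $f$
restricts to a map $p:Z\to S$ and to an isomorphism
$X\setminus Z\to Y\setminus S$. Assume that (A) and (B) hold and that
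$\mathcal I_S\to Rf_*\mathcal I_Z$ is an isomorphism. Then
$g^*=(f^*,\iota^*):D(Y)\to D(X')$ is a $t$-exact equivalence. In
particular $\coh(X')=\coh(Y)$.
\end{proposition}
\begin{proof}
The functor $g^*$ has the bounded right adjoint
\[
g_*(A,G)=f_*A\times_{\iota_*p_*p^*G}\iota_*G,
\]
and $g_*j_*=\iota_*$. By the projection formula, the fibre of
$g_*g^*M\to\iota_*\iota^*M$ is
$f_*(\mathcal I_Z\otimes^L f^*M)=\mathcal I_S\otimes^L M$. Hence
$M\to g_*g^*M$ is invertible.

Assume that $g_*C=0$. Restricting to $Y\setminus S$, we see that the
cohomology of $\pi^*C$ is supported on $Z$. By the proof of Theorem
\ref{main}, all $H^aC$ then lie in $\Lscr$. Now $g_*$ sends non-zero
objects of $\Lscr$ to non-zero sheaves. Since $g_*$ is bounded, it
follows that $g_*H^aC=H^ag_*C=0$, and so $C=0$. Thus $g^*$ is an
equivalence. By Nakayama's lemma $M\le0$ if and only if $g^*M\le0$, since
$X\sqcup S\to Y$ is surjective. So $g^*$ is $t$-exact.
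\end{proof}

The hypotheses hold when $f$ is the blowup of a regularly embedded
subspace $S$ and $Z$ is the exceptional divisor. If $S$ is a smooth point
of a surface, then $\pi^*$ identifies $D^b(X')$ with
${}^\perp\Oscr_Z(Z)$, and $\coh(X')$ with the heart $\Cscr_N$ for
$N=\Oscr_Z(Z)$. This is the main theorem of \cite{VdB1}.

\end{document}
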